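# The number of Hadamard matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H(n)$ be the number of Hadamard matrices of order $n$. Ferber, Jain and Zhao conjectured that $H(n)=2^{O(n\log n)}$, and noted that even $H(n)=2^{o(n^2)}$ was open. We disprove the conjecture using the local-automorphism method of Krotov and Avgustinovich. We show that $\log H(n)\ge \frac14 n\log^2 n-n$ for powers of two, and that $\log H(n)=\Omega(n\log^2 n)$ for infinitely many $n\equiv4\pmod 8$. We also prove the weaker statement, in the form $H(n)\le 2^{O(n^2/\log n)}$.

## 1. Introduction

A *sign matrix* has all entries $\pm1$. An $n\times n$ sign matrix $A$ is *Hadamard* if $AA^T=nI$. Throughout, $\log=\log_2$.

### Previous results

**Upper bounds.** A rank argument gives $H(n)\le 2^{\binom{n+1}2}$. The best bound I know of is due to Ferber, Jain and Zhao [4]:
$$H(n)\le 2^{(1-c)n^2/2}$$
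for some $c>0$ and all large $n$.

**Lower bounds.** If one Hadamard matrix of order $n$ exists, permuting its rows and columns gives $2^{\Theta(n\log n)}$ of them. Lam, Lam and Tonchev [10, 11] and Merchant [12] constructed factorially many inequivalent Hadamard matrices and designs. The exponents in these bounds are also $O(n\log n)$.

Ferber, Jain and Zhao conjectured that this is the truth.

**Conjecture** ([4], Conjecture 1.4 of the arXiv version). For $n$ divisible by $4$, $H(n)=2^{O(n\log n)}$.

They add that a bound $H(n)=2^{o(n^2)}$ "will already be very interesting, and will likely require new ideas".

### New results

We settle both questions.

**Theorem 1.** The conjecture is false.

(a) Suppose a Hadamard matrix of order $m$ exists, and let $n=2^km$. Then
$$H(n)\ \ge\ 2^n\,n!\,\prod_{j=0}^{k-1}\big((2^jm)!\big)^{2^{k-1-j}},$$
and consequently
$$\log H(n)\ \ge\ \frac n4\big(\log^2n-\log^2m\big)-n.$$

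(b) There is $c>0$ such that $\log H(4p)\ge c\,p\log^2p$ for infinitely many primes $p$.

An equivalence class under signed row and column permutations has at most $(2^nn!)^2$ members. So the logarithmic bounds also hold for inequivalent matrices, up to an additive $O(n\log n)$.

For the upper bound, write $a_1,\dots,a_n$ for the rows of $A$. Call a family $\mathcal F$ of $n\times n$ sign matrices *Gram-determined* if there are functions $g_{ik}$ such that
$$\langle a_i,a_k\rangle=g_{ik}(a_i)\qquad\text{for all }A\in\mathcal F\text{ and all }i\ne k.$$
For example, the sign matrices satisfying $AA^T=G$, for a fixed $G$, form such a family.

**Theorem 2.** There is an absolute constant $C$ such that every Gram-determined family of $n\times n$ sign matrices, $n\ge2$, has at most $2^{Cn^2/\log n}$ members. In particular,
$$H(n)\le 2^{Cn^2/\log n}.$$
The bound for families is sharp up to the value of $C$, even for families with a fixed Gram matrix.

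Thus, for $n$ a power of two,
$$\tfrac14n\log^2n-n\ \le\ \log H(n)\ \le\ Cn^2/\log n .$$
The true order of $\log H(n)$ remains open. Section 5 gives consequences for strongly regular graphs and linear circuits.

### Methods

The idea behind Theorem 1 comes from Krotov and Avgustinovich's lower bound on the number of perfect codes [9]. They move part of a code by a *local automorphism*, an isometry that preserves the neighbourhood of that part. They do this independently at every level of a nested decomposition, and use coset representatives to avoid overcounting.

For Hadamard matrices, one level of this procedure is the classical doubling construction. The extra logarithm comes from using all levels at once. Part (b) also uses a construction of Miyamoto [13].

Theorem 2 uses different tools. It combines a fingerprint argument in the style of Kleitman and Winston [8] with a new lemma on discrete Gaussians. That lemma relies on an inequality of Regev and Stephens-Davidowitz [15], whose short proof we include.

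## 2. Local automorphisms: proof of Theorem 1(a)

The analogue of the neighbourhood of part of a code is the linear span of a set of rows. Suppose a signed column permutation preserves the span of some rows of a Hadamard matrix. Applying it to those rows alone gives another Hadamard matrix.

Let $A_0$ be Hadamard of order $m$, and let $S=\begin{pmatrix}1&1\\1&-1\end{pmatrix}$. For each $j\le k$, the rows of $S^{\otimes k}\otimes A_0$ split into the components
$$w\otimes(S^{\otimes j}\otimes A_0),\qquad w\text{ a row of }S^{\otimes(k-j)}.$$
Such a component spans $w\otimes\mathbb R^{2^jm}$. So $I\otimes P$ is a local automorphism of it for every permutation matrix $P$ of order $2^jm$. The recursion below applies these at all levels, without repetition.

Call two matrices *column-equivalent* if they differ by permuting and negating columns. For Hadamard matrices $A,B$ and a permutation matrix $P$, all of order $r$, put
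$$\Delta(A,B,P)=\begin{pmatrix}A&A\\ BP&-BP\end{pmatrix}.$$
This is a Hadamard matrix of order $2r$.

**Lemma 3.** Let $\mathcal T$ be a set of pairwise column-inequivalent Hadamard matrices of order $r$. Then the $r!\,|\mathcal T|^2$ matrices $\Delta(A,B,P)$ with $A,B\in\mathcal T$ are pairwise column-inequivalent.

*Proof.* Suppose $\Delta(A,B,P)$ and $\Delta(A',B',P')$ are column-equivalent. The columns of a Hadamard matrix are distinct even up to sign. Comparing top halves shows that $A$ and $A'$ have the same set of columns up to sign, so $A=A'$. Comparing bottom halves gives $B=B'$.

A column of $\Delta(A,B,P)$ whose top half is $\pm Ae_i$ has bottom half $\pm BPe_i$. Hence $BP'e_i=\pm BPe_i$ for every $i$. Since $B$ is invertible, $P'=P$. ∎

Define
$$\mathcal T_0=\{A_0\},\qquad \mathcal T_{j+1}=\{\Delta(A,B,P):A,B\in\mathcal T_j,\ P\text{ a permutation matrix}\}.$$
By Lemma 3, the members of $\mathcal T_k$ are pairwise column-inequivalent, and
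$$|\mathcal T_k|=\prod_{j=0}^{k-1}\big((2^jm)!\big)^{2^{k-1-j}}.$$
Hadamard matrices are invertible, so each column-equivalence class has exactly $2^nn!$ members. This proves the first inequality.

Using $r!\ge(r/e)^r$,
$$
\begin{aligned}
\log|\mathcal T_k|&\ge\frac n2\sum_{j=0}^{k-1}(\log m+j-\log e)\\
&=\frac n4(\log^2n-\log^2m)-\Big(\frac14+\frac{\log e}2\Big)kn\\
&\ge\frac n4(\log^2n-\log^2m)-kn .
\end{aligned}\tag{1}
$$
Finally, $\log(2^nn!)\ge n\log n-n\ge kn-n$, which gives the second inequality. Taking $m=1$ disproves the conjecture. ∎

## 3. Orders $4p$: proof of Theorem 1(b)

For an odd prime $p$ there is no Hadamard matrix of order $2p$, so doubling cannot reach order $4p$. Instead we transfer the count through Miyamoto's construction [13], written in a form that makes its injectivity clear.

**Lemma 4.** If $p\equiv1\pmod4$ is prime, then $H(4p)\ge H(p-1)$.

*Proof.* Paley's conference matrix of order $p+1$ is symmetric, has zero diagonal and entries $\pm1$ elsewhere, and has square $pI$. Write it as
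$$\begin{pmatrix}X&E^T\\E&D\end{pmatrix},\qquad X=\begin{pmatrix}0&1\\1&0\end{pmatrix}.$$
Then
$$E^TE=(p-1)I,\qquad EX+DE=0,\qquad EE^T+D^2=pI.$$
Given a Hadamard matrix $A$ of order $p-1$, set
$$U=\begin{pmatrix}D&0\\0&D\end{pmatrix},\quad V=\begin{pmatrix}I&A\\-A^T&I\end{pmatrix},\quad F=\begin{pmatrix}E&E\\E&-E\end{pmatrix},\quad Y=\begin{pmatrix}X&0\\0&X\end{pmatrix}.$$
The supports of $U$ and $V$ are complementary, so $U\pm V$ are sign matrices. Moreover,
$$VV^T=pI,\quad FF^T+2U^2=2pI,\quad F^TF=2(p-1)I,\quad FY+UF=0.$$
These identities show that the $4p\times4p$ matrix
$$M=\begin{pmatrix}2Y&F^T&F^T\\F&U+V&U-V\\F&U-V&U+V\end{pmatrix}$$
satisfies $MM^T=4pI$.

Multiply the first four rows of $M$ on the left by the orthogonal matrix $Q=\frac12J-I$, where $J$ is the all-ones matrix. The block $2QY$ is a sign matrix. Each column $x$ of $F^T$ is a sign vector with an even number of minus signs. Its sum is therefore $0$ or $\pm4$, and $Qx=\pm x$.

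The result is a Hadamard matrix of order $4p$, and $A$ can be read off from its block $U+V$. ∎

We use two published results.

* (Craigen [2].) For every odd $u$ there is a Hadamard matrix of order $2^tu$ for some $t\le\frac23\log u+O(1)$.
* (Iwaniec [6]; see also Chang [1].) As $k\to\infty$, the least prime $p\equiv1\pmod{2^k}$ satisfies $p\le2^{(12/5+o(1))k}$.

Take such a prime, and write $p-1=2^au$ with $u$ odd. Then
$$a\ge\big(\tfrac5{12}-o(1)\big)\log p,\qquad \log u\le\big(\tfrac7{12}+o(1)\big)\log p.$$
Let $m=2^tu$ be the order supplied by Craigen's theorem. Then $p-1=2^jm$, where
$$j=a-t\ge\big(\tfrac5{12}-\tfrac7{18}-o(1)\big)\log p=\big(\tfrac1{36}-o(1)\big)\log p.$$
Since $\log^2(p-1)-\log^2m\ge j\log(p-1)$, Lemma 4 and part (a) give
$$\log H(4p)\ge\frac{p-1}4\,j\log(p-1)-p=\Omega(p\log^2p).\qquad∎$$

## 4. Proof of Theorem 2

We may assume that $n$ exceeds a suitable absolute constant.

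### 4.1. A lemma on discrete Gaussians

For an integer $t\ge16$ and a set $L\subseteq\mathbb Z^n$, put
$$\sigma=t^3,\qquad \rho_t(L)=\sum_{z\in L}e^{-|z|^2/(2\sigma^2)}.$$
Let $K=n^{1/4}$, and let $\Lambda$ be a subgroup of $\mathbb Z^n$ of any rank. Call $x\in\{\pm1\}^n$ *quiet for $(\Lambda,t)$* if
$$\rho_t(\Lambda\cap x^\perp)\ge\rho_t(\Lambda)/K.$$

**Lemma 5.** Let $n$ be sufficiently large, and let $t$ be an integer with $16\le t\le n^{1/3}$. For every subgroup $\Lambda\le\mathbb Z^n$, each coset of $\Lambda$ contains at most $(et)^{n/t}$ vectors that are quiet for $(\Lambda,t)$.

*Proof.* Let $Z$ be the random element of $\Lambda$ with $\Pr(Z=z)$ proportional to $e^{-|z|^2/(2\sigma^2)}$. Write $\chi(u)=e^{2\pi iu}$ and
$$f(a)=\mathbb E\,\chi(\langle a,Z\rangle)\qquad(a\in\mathbb R^n).$$
The function $f$ is real, continuous and at most $1$.

**Step 1: the inequality of [15].** We show that
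$$f(a)\ge0\quad\text{and}\quad f(a+b)\ge f(a)^2f(b)^2.\tag{2}$$
For $c\in\Lambda/2\Lambda$, let
$$h_c(a)=\frac1{\rho_t(\Lambda)}\sum_{u\in c}e^{-|u|^2/(4\sigma^2)}\chi(\langle a,u\rangle/2).$$
This is real, because $c=-c$.

The map $(z,w)\mapsto(z+w,z-w)$ is a bijection from $\Lambda^2$ onto the pairs in $\Lambda^2$ that are congruent modulo $2\Lambda$. Making this substitution in the double sum for $f(a)f(b)$ gives
$$f(a)f(b)=\sum_c h_c(a+b)\,h_c(a-b).$$
Taking $b=0$ gives $f(a)=\sum_ch_c(a)^2\ge0$. By Cauchy–Schwarz,
$$f(a)^2f(b)^2\le f(a+b)f(a-b)\le f(a+b).$$

**Step 2: a lower bound for $f$ along quiet directions.** Put $\beta=(2K)^{16K^2}$. We show that if $x$ is quiet, then
$$f(\theta x)\ge1/\beta\qquad\text{for all }\theta\in\mathbb R/\mathbb Z.\tag{3}$$
We have
$$\int_0^1f(\theta x)\,d\theta=\Pr(\langle x,Z\rangle=0)\ge1/K.$$
So the compact set $S_0=\{\theta:f(\theta x)\ge1/(2K)\}$ has measure at least $1/(2K)$. Let $S_{j+1}=S_j+S_j$. By (2) and induction, $f(\theta x)\ge(2K)^{-4^j}$ on $S_j$.

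Raikov's inequality [14] states that $\mu(S+S)\ge\min\{1,2\mu(S)\}$ for compact $S\subseteq\mathbb R/\mathbb Z$. Hence, for $r=\lceil\log(2K)\rceil$, the compact set $S_r$ has measure $1$ and is the whole circle. Since $4^r\le16K^2$, (3) follows.

Note that $\ln\beta=O(\sqrt n\log n)$, while $n/t\ge n^{2/3}$. So for large $n$,
$$4\beta\le e^{n/t}.\tag{4}$$

**Step 3: a diagonal matrix.** Let $\mathcal C$ be the set of quiet vectors in one coset. We may assume it is nonempty, and we fix $x_0\in\mathcal C$. For $x\in\mathcal C$ and $z\in\Lambda$, define
$$\varphi_x(z)=\int_0^1\frac{\chi\big(\theta(\langle x,z+x_0\rangle-n)\big)}{f(\theta x)}\,d\theta.$$
By (3), $|\varphi_x|\le\beta$. Sign vectors satisfy $\langle x,y\rangle=n$ only when $x=y$. Therefore, for $x,y\in\mathcal C$,
$$\mathbb E\,\varphi_x(Z+y-x_0)=\int_0^1\chi\big(\theta(\langle x,y\rangle-n)\big)\,d\theta=\delta_{xy}.\tag{5}$$

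For $d\in\Lambda$ and any bounded function $\varphi$, shifting the summation variable gives
$$\mathbb E\big[\varphi(Z)\,e^{\langle d,Z\rangle/\sigma^2}\big]=e^{|d|^2/(2\sigma^2)}\,\mathbb E\,\varphi(Z+d).\tag{6}$$
For $y\in\mathcal C$ we have $y-x_0\in\Lambda$ and $|y-x_0|^2\le4n$. Put $u_y=\langle y-x_0,Z\rangle/\sigma^2$. By (5) and (6), the matrix
$$N_{xy}=\mathbb E[\varphi_x(Z)e^{u_y}]\qquad(x,y\in\mathcal C)$$
is diagonal, with real diagonal entries at least $1$.

Applying (6) with $\varphi=1$ and $d=\pm t^2(y-x_0)$ also gives
$$\mathbb E\,e^{\pm t^2u_y}\le e^{2t^4n/\sigma^2}=e^{2n/t^2}.\tag{7}$$

**Step 4: a low-rank approximation.** Let $\ell=\lfloor n/t\rfloor$ and $T(u)=\sum_{i=0}^{\ell}u^i/i!$. For real $u$,
$$|e^u-T(u)|\le\sum_{i>\ell}\frac{|u|^i}{i!}\le t^{-2(\ell+1)}e^{t^2|u|}\le t^{-2n/t}\big(e^{t^2u}+e^{-t^2u}\big).$$
Define $M_{xy}=\mathbb E[\varphi_x(Z)T(u_y)]$. By (7),
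$$|M_{xy}-N_{xy}|\le\varepsilon:=2\beta\,t^{-2n/t}e^{2n/t^2}.$$

For fixed $x$, the entry $M_{xy}$ is a polynomial of degree at most $\ell$ in $y$. On sign vectors this polynomial can be taken multilinear. Hence
$$\operatorname{rank}M\le R:=\sum_{i\le\ell}\binom ni\le t^{n/t}(1+1/t)^n\le(et)^{n/t}.$$
By (4) and $t\ge16$,
$$(R+1)\varepsilon\le2R\varepsilon\le4\beta\,(e/t)^{n/t}e^{2n/t^2}\le\big(e^{2+2/t}/t\big)^{n/t}<1.$$

Suppose $|\mathcal C|>R$, and take a principal submatrix of $M$ of order $R+1$. Its diagonal entries have modulus at least $1-\varepsilon>R\varepsilon$, and its other entries have modulus at most $\varepsilon$. It is strictly diagonally dominant, hence nonsingular. This contradicts $\operatorname{rank}M\le R$. So $|\mathcal C|\le R\le(et)^{n/t}$. ∎

### 4.2. Counting the matrices

Let $\mathcal F$ be Gram-determined. Put $t_j=2^{j+3}$ for $j\ge1$, and let $s$ be least with $t_s\ge\log^2n$. For large $n$, Lemma 5 applies to $t_1,\dots,t_s$.

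**Choosing the fingerprints.** Fix $A\in\mathcal F$. For $I\subseteq[n]$, let
$$\Lambda(I)=\{z\in\mathbb Z^n:\langle a_i,z\rangle=0\text{ for all }i\in I\}.$$
We construct a chain $\emptyset=I_0\subseteq I_1\subseteq\dots\subseteq I_s$. At stage $j$, start with $I=I_{j-1}$. While some row $a_i$ is not quiet for $(\Lambda(I),t_j)$, add the least such $i$ to $I$. Let $I_j$ be the final set.

Each addition divides $\rho_{t_j}(\Lambda(I))$ by more than $n^{1/4}$. On the other hand,
$$1\le\rho_{t_j}(\Lambda(I))\le\rho_{t_j}(\mathbb Z^n)\le\big(1+\sqrt{2\pi}\,t_j^3\big)^n\le t_j^{4n}.$$
Consequently,
$$|I_j\setminus I_{j-1}|\le\frac{16(j+3)\,n}{\log n}.\tag{8}$$
At the end of stage $j$, every row of $A$ is quiet for $(\Lambda(I_j),t_j)$.

**Revealing the rows.** There are at most $(s+1)^n$ chains. Fix one that occurs, and count the matrices that produce it. Reveal the rows in $I_1$, then those in $I_2\setminus I_1$, and so on, and finally those outside $I_s$.

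Each row in $I_1$ has at most $2^n$ possibilities. Now suppose the rows in $I_j$ are known, where $j\ge1$, and let $k\notin I_j$. Then $\Lambda(I_j)$ is known. So are the numbers $\langle a_i,a_k\rangle=g_{ik}(a_i)$ for $i\in I_j$, and they determine the coset of $\Lambda(I_j)$ containing $a_k$.

Since $a_k$ is quiet, Lemma 5 leaves at most $(et_j)^{n/t_j}\le2^{b_jn}$ possibilities for it, where
$$b_j=(j+5)\,2^{-j-3}.$$
Setting $b_0=1$ and using (8), we obtain
$$\log|\mathcal F|\le n\log(s+1)+\frac{16n^2}{\log n}\sum_{j\ge1}(j+3)b_{j-1}+b_sn^2.$$
The series converges, $s=O(\log\log n)$, and $b_s=O(\log\log n/\log^2n)$. Hence $\log|\mathcal F|=O(n^2/\log n)$.

### 4.3. Sharpness

Let $r=\lfloor n/\log(n+1)\rfloor$. The $2^{rn}$ sign matrices of size $r\times n$ have at most $(n+1)^{\binom r2}\le2^{rn/2}$ different Gram matrices. So at least $2^{rn/2}$ of them share a Gram matrix.

Append to each of these $n-r$ copies of its first row. This gives $2^{\Omega(n^2/\log n)}$ square sign matrices with a common Gram matrix, and completes the proof of Theorem 2. ∎

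## 5. Two consequences

**Corollary 6.** Let $\mathrm{srg}(v)$ be the number of isomorphism classes of strongly regular graphs on $v$ vertices. Then $\log\mathrm{srg}(v)=O(v^2/\log v)$. For $v=4^k$,
$$\log\mathrm{srg}(v)\ge\tfrac1{16}v\log^2v-O(v\log v).$$

*Proof.* Let $A$ be the adjacency matrix of a strongly regular graph with parameters $(v,d,\lambda,\mu)$. Distinct rows $i,j$ of $J-2A$ have inner product $v-4d+4\lambda$ or $v-4d+4\mu$, according to the $j$th entry of row $i$. So each of the at most $v^3$ parameter sets gives a Gram-determined family, and Theorem 2 gives the upper bound.

For the lower bound we use a standard block construction (compare [17, 7, 5]). Let $r=2^k$, so that $v=r^2$. For each $a\in\mathbb F_2^k$, choose a Hadamard matrix $B_a$ of order $r$, with rows indexed by $\mathbb F_2^k$ and with row $0$ all ones. Put
$$M_{(a,x),(b,y)}=B_a(a+b,x)\,B_b(a+b,y).$$
This matrix is symmetric, with unit diagonal and all row sums equal to $r$. Summing first over $y$ and then over $b$ shows that $MM^T=vI$. Hence $A=(J-M)/2$ is an adjacency matrix with
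$$A^2=\frac v4I+\frac{v-2r}4J,$$
so its graph is strongly regular.

There are $(H(r)/2^r)^r$ choices of $(B_a)$. The matrix $M$ determines every row of every $B_a$ up to sign, so at most $2^v$ choices give the same $M$. Dividing by $2^vv!$ and applying Theorem 1(a) with $m=1$ gives the bound. ∎

A *linear circuit* has gates computing $\alpha u+\beta w$, where $u,w$ are inputs or earlier gates and $\alpha,\beta\in\mathbb C$ are arbitrary. The next corollary shows that the order $n\log^2n$ is exact for Hadamard matrices with a fast transform.

**Corollary 7.** Let $n=2^k$. The number of Hadamard matrices of order $n$ computed by linear circuits with at most $n\log n$ gates is $2^{\Theta(n\log^2n)}$. Moreover, all but an $o(1)$ fraction of the Hadamard matrices of order $n$ require $\Omega(n\log n)$ gates.

*Proof.* The matrix $\Delta(A,B,P)$ maps $(x,y)$ to $(A(x+y),BP(x-y))$. Starting from $A_0=(1)$, induction shows that every member of $\mathcal T_k$ has a circuit with $n\log n$ gates. By (1), there are $2^{\Omega(n\log^2n)}$ such members.

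Conversely, a circuit with $s\ge n$ gates has at most $(n+s)^{2s+n}$ possible wirings. For a fixed wiring, the $n^2$ entries $A_{ij}$ of the computed matrix are polynomials of degree at most $s$ in the $2s$ coefficients. A sign matrix is determined by which of the polynomials $A_{ij}-1$ vanish.

By Rónyai, Babai and Ganapathy [16], $q$ polynomials of degree at most $d$ in $r$ variables have at most $\binom{qd+r}{r}$ zero patterns. So at most $2^{O(s\log s)}$ sign matrices have circuits with at most $s$ gates.

Taking $s=n\log n$ proves the first claim. Taking $s=\lfloor cn\log n\rfloor$ with $c>0$ small, and comparing with Theorem 1(a), proves the second. ∎

For background on the classical constructions used here (Sylvester, Paley and Miyamoto), see the survey [3].

## References

1. M.-C. Chang, Short character sums for composite moduli, *J. Anal. Math.* 123 (2014).
2. R. Craigen, Signed groups, sequences, and the asymptotic existence of Hadamard matrices, *J. Combin. Theory Ser. A* 71 (1995).
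3. R. Egan, I. S. Kotsireas, S. London, P. Ó Catháin, Recent progress in the construction of Hadamard matrices, arXiv:2610.27175.
4. A. Ferber, V. Jain, Y. Zhao, On the number of Hadamard matrices via anti-concentration, *Combin. Probab. Comput.* 31 (2022); arXiv:1808.07222.
5. D. G. Fon-Der-Flaass, New prolific constructions of strongly regular graphs, *Adv. Geom.* 2 (2002).
6. H. Iwaniec, On zeros of Dirichlet's $L$ series, *Invent. Math.* 23 (1974).
7. H. Kharaghani, New class of weighing matrices, *Ars Combin.* 19 (1985).
8. D. J. Kleitman, K. J. Winston, On the number of graphs without 4-cycles, *Discrete Math.* 41 (1982).
9. D. S. Krotov, S. V. Avgustinovich, On the number of 1-perfect binary codes: a lower bound, *IEEE Trans. Inform. Theory* 54 (2008), 1760–1765.
10. C. Lam, S. Lam, V. D. Tonchev, Bounds on the number of affine, symmetric, and Hadamard designs and matrices, *J. Combin. Theory Ser. A* 92 (2000).
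11. C. Lam, S. Lam, V. D. Tonchev, Bounds on the number of Hadamard designs of even order, *J. Combin. Des.* 9 (2001), 363–378.
12. E. Merchant, Structure and automorphism groups of Hadamard designs, *J. Algebraic Combin.* 24 (2006), 137–155.
13. M. Miyamoto, A construction of Hadamard matrices, *J. Combin. Theory Ser. A* 57 (1991).
14. D. A. Raikov, On the addition of point-sets in the sense of Schnirelmann, *Mat. Sbornik* 5(47) (1939).
15. O. Regev, N. Stephens-Davidowitz, An inequality for Gaussians on lattices, *SIAM J. Discrete Math.* 31 (2017); arXiv:1502.04796.
16. L. Rónyai, L. Babai, M. K. Ganapathy, On the number of zero-patterns of a sequence of polynomials, *J. Amer. Math. Soc.* 14 (2001).
17. W. D. Wallis, Construction of strongly regular graphs using affine designs, *Bull. Austral. Math. Soc.* 4 (1971).
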